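\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\e}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hypo}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
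\numberwithin{equation}{section}

\title[Exponentially small random perturbations]{Tunneling and the shape of
the spectrum of analytic non-selfadjoint operators under exponentially small
random perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $P_h$ be a non-selfadjoint $h$-pseudodifferential operator on $\R^n$,
$n\geq1$, with analytic principal symbol $p$. We assume that $\{p,\overline p\}$
and $\{p,\{p,\overline p\}\}$ have no common zero at the energies under
consideration. For a confining Schr\"odinger operator with a non-real analytic
potential, this holds near almost every energy.

For every sufficiently small fixed $\tau>0$ we determine the limiting
distribution of the eigenvalues of $P_h$ under a Gaussian perturbation of size
$\e^{-\tau/h}$. It is the Weyl law of a complex deformation $\Lambda_\tau$ of
phase space, which we construct by solving a degenerate, fully nonlinear double
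obstacle problem. In dimension one this law gives mass to curves. In higher
dimension it differs from the usual Weyl law even in the bulk. The main step is
a Weyl law for the exponentially small singular values of $P_h-z$, which in
dimension greater than one was known only for model operators.

\vskip.4cm
\noindent\textbf{R\'esum\'e.}
Sous une hypoth\`ese sur les crochets de Poisson, nous d\'eterminons en toute
dimension la r\'epartition limite des valeurs propres d'un op\'erateur
semiclassique analytique non-autoadjoint soumis \`a un bruit gaussien de taille
$\e^{-\tau/h}$, pour $\tau>0$ petit. C'est la loi de Weyl d'une d\'eformation
complexe de l'espace des phases, solution d'un probl\`eme \`a double obstacle.
L'\'etape principale est une loi de Weyl pour les valeurs singuli\`eres
exponentiellement petites.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
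The eigenvalues of a non-normal operator can move a long way under a tiny
perturbation, and the norm of the resolvent measures how tiny that perturbation
may be \cite{TE}. For a semiclassical operator with an analytic symbol, the
resolvent is typically of size $\e^{c/h}$ inside the range of the symbol
\cite{DSZ}. Two different pictures of the spectrum have emerged for such
operators. The unperturbed eigenvalues are governed by the complexified phase
space, whereas after a random perturbation of polynomial size they follow the
Weyl law of the real phase space. The passage from one picture to the other is
expected at couplings $\e^{-\tau/h}$ with $\tau>0$ fixed, where the
perturbation competes with tunneling.

Vogel \cite{Vo} analyzed this regime for a first order operator on the circle.
We treat it here, for small $\tau$, for a general class of analytic operators
in every dimension.

\subsection{The operator}
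Let $m\geq1$ be a smooth order function on $\R^{2n}$, so that
$m(\rho)\leq C\langle\rho-\rho'\rangle^{C}m(\rho')$ and
$\partial^\alpha m=\mO(m)$. Suppose that $m(\rho)\to\infty$ as
$|\rho|\to\infty$.

\begin{hypo}[\textbf{Analyticity and ellipticity}]\label{H1}
The symbols $p_h$ and $p$ are holomorphic in a tube
$\{\rho\in\C^{2n}:|\Ima\rho|<1/C\}$, where they satisfy
\[
 |p(\rho)|\leq Cm(\Rea\rho),\qquad |p_h(\rho)-p(\rho)|\leq Ch\,m(\Rea\rho).
\]
Moreover, $|p(\rho)|\geq m(\rho)/C$ for large real $\rho$, and
$\Sigma:=p(\R^{2n})\neq\C$.
\end{hypo}

Let $P_h=p_h^w(x,hD_x)$ be the Weyl quantization, with domain the Sobolev space
$H(m)\subset L^2(\R^n)$. For small $h$ this operator is closed and has compact
resolvent, and $P_h-z$ is Fredholm of index $0$ for every $z$; see
\cite{DiSj,Zw} for the calculus. Unless stated otherwise, preimages and regular
values of $p$ refer to the proper map $p:\R^{2n}\to\C$. With
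$\{f,g\}=f'_\xi\cdot g'_x-f'_x\cdot g'_\xi$, we put
\[
 b:=\frac1{2i}\{p,\overline p\}.
\]
Quasimodes of $P_h-z$ live where $p=z$ and $b>0$, and those of its adjoint live
where $p=z$ and $b<0$.

\begin{hypo}[\textbf{Bracket condition}]\label{H2}
The set $\Omega\subset\C$ is open and bounded, and $\{p,b\}\neq0$ at every
point of $p^{-1}(\overline\Omega)$ where $b=0$.
\end{hypo}

We allow $\Omega$ to meet $\partial\Sigma$ and to contain other critical values
of $p$. The basic example is
\[
 P_h=-h^2\Delta+q(x),
\]
where $q$ is holomorphic and $\mO(\langle x\rangle^k)$, $k>0$, in a tube around
$\R^n$, with $\Rea q\geq-C$ and $|q|\geq|x|^k/C$ for large real $x$. Here
$b=-2\xi\cdot\nabla\Ima q$ and $\Ima\{p,b\}=2|\nabla\Ima q|^2$. Hence Hypothesis
\ref{H2} holds as soon as $\Ima z$ is a regular value of $\Ima q$ for all
$z\in\overline\Omega$. Nothing is assumed about the classical dynamics.

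\subsection{The random perturbation}
Let $e^1,\dots,e^N$ be the orthonormal Hermite eigenfunctions of
$-h^2\Delta+|x|^2$ with eigenvalue at most $C_1$. The constant $C_1$ is large
enough, depending on $p$ and $\Omega$. Thus $N\asymp h^{-n}$. We consider
\begin{equation}\label{Pdelta}
 P_h^\delta:=P_h+\delta Q_\omega,\qquad
 Q_\omega u:=\sum_{j,k=1}^N\alpha_{jk}\,(u|e^k)\,e^j,
\end{equation}
with independent $\alpha_{jk}$ of law $\mathcal N_\C(0,1)$, and with
\begin{equation}\label{delta}
 h\ln(1/\delta)\longrightarrow\tau>0,\qquad h\to0.
\end{equation}
The event $\mathcal G:=\{\|Q_\omega\|_{HS}\leq2N\}$ has probability at least
$1-\e^{-N^2/C}$. On it, $P_h^\delta$ has discrete spectrum for small $h$.

\subsection{Earlier results and aim of this work}
Probabilistic Weyl laws state that the eigenvalues of $P_h^\delta$ are
distributed according to $(2\pi h)^{-n}p_*(dx\,d\xi)$. They are due to Hager
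\cite{Ha1,Ha2} and Bordeaux Montrieux \cite{BM1} in dimension one, and to Hager
and Sj\"ostrand \cite{HaSj,Sj} in any dimension; see \cite{CZ} for quantized
tori. In higher dimension, the remainder estimates in these works are
$o(h^{-n})$ only if $h\ln(1/\delta)\to0$.

For Hager's operator $hD_x+g(x)$ on the circle, Vogel \cite{Vo} computed the
mean density of eigenvalues in terms of an explicit action $S(z)$. Under
\eqref{delta}, the Weyl law holds where $S>\tau$, the region $S<\tau$ is empty,
and the missing eigenvalues gather along the lines $S=\tau$. The proof rests on
the fact that $P_h-z$ has a single small singular value, which can be computed
from the solutions of a first order ordinary differential equation. For general
one-dimensional operators, Bordeaux Montrieux \cite{BM2} studied the resolvent
very close to $\partial\Sigma$.

In dimension $n$ there are about $h^{1-n}$ small singular values. Sj\"ostrand
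and Vogel \cite{SjVo} singled out the bracket condition above and counted these
singular values for two separable $\db$ operators. They suggested that a general
result should involve action integrals in the complex energy surface. The work
closest to ours is that of Hitrik, Sj\"ostrand and Vogel \cite{HSV}. They obtain
a Weyl law for the singular values below $\e^{-\tau/h}$ of the weighted $\db$
operator on a compact Riemann surface, by means of a double obstacle problem for
the Laplacian on that surface. They point to general analytic operators as an
open direction. Earlier, Melin and Sj\"ostrand \cite{MeSj} had bounded
determinants from above by $\int_\Lambda\ln|p|$, for complex deformations
$\Lambda$ of phase space. They found that the bracket of $p$ and $\overline p$
vanishes on $p^{-1}(0)\cap\Lambda$ when $\Lambda$ is critical, and they raised
the problem of finding an optimal $\Lambda$.

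We take the idea of a double obstacle from \cite{HSV} and the deformations from
\cite{MeSj}. Our aim is to solve the resulting obstacle problem on phase space,
which is fully nonlinear and degenerate, and to show that its solution gives the
exact asymptotics both of the exponentially small singular values of $P_h-z$ and
of the eigenvalues of $P_h^\delta$. Our results concern $0<\tau<\tau_0$, with
$\tau_0$ independent of $h$, and they give the leading order in $h$. For their
respective models, \cite{Vo} and \cite{HSV} also cover larger $\tau$ and need no
analyticity, and \cite{Vo} resolves the fine profile of the density.

\medskip
\noindent\textbf{Outline.}
The results are stated in Section \ref{sec:main}. Section \ref{sec:geom}
contains two computations on deformed phase spaces, and Section \ref{sec:fb}
solves the obstacle problem. In Section \ref{sec:weighted} we count small
singular values in weighted spaces, and in Section \ref{sec:tunnel} we transfer
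the count to $L^2$. Sections \ref{sec:det} and \ref{sec:eig} deal with the
random operator.

\begin{rem}
We write $L(dz)$ for Lebesgue measure and $a^\pm=\max(\pm a,0)$. For a real
function $\phi$ on $\C^n\simeq\R^{2n}$, $\phi'$ and $\phi''$ are the real
gradient and Hessian, and the latter is extended bilinearly to complex vectors.
Constants never depend on $h$.
\end{rem}

\section{Main results}\label{sec:main}
Hypotheses \ref{H1} and \ref{H2} are in force from now on.

\subsection{The deformed phase space}
On $\C^{2n}$ we use the coordinates $w=(x-i\xi)/\sqrt2$ and $v=(x+i\xi)/\sqrt2$,
and we write $p=p(w,v)$. The symplectic form is
$\sigma=\sum d\xi_j\wedge dx_j=i\sum dw_j\wedge dv_j$. The real phase space is
$\{v=\overline w\}$, and we identify it with $\C^n_w$.

\begin{defn}\label{def:weight}
A \emph{weight} is a compactly supported $\phi\in\mathcal C^{1,1}(\C^n;\R)$ with
$\|\phi'\|_\infty+\|\phi''\|_\infty\leq c_0$. Here $c_0>0$ is small and depends
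only on $n$ and on the tube in Hypothesis \ref{H1}. We put
\[
 \Psi:=|w|^2+2\phi,\qquad
 \Lambda_\phi:=\{(w,\partial_w\Psi(w)):w\in\C^n\}\subset\C^{2n}.
\]
The restriction of $\sigma$ to $\Lambda_\phi\simeq\C^n_w$ is the real symplectic
form $\sigma_\phi=i\partial\db\Psi$. We denote its Poisson bracket by
$\{\cdot,\cdot\}_\phi$ and its volume by
$\vol_\phi=2^n\det(\partial_j\db_k\Psi)L(dw)$. Finally,
\[
 p_\phi:=p|_{\Lambda_\phi},\qquad
 b_\phi:=\frac1{2i}\{p_\phi,\overline{p_\phi}\}_\phi .
\]
\end{defn}

Quantities involving $\phi''$ are defined almost everywhere. Where $\phi$ is
locally constant, $\Lambda_\phi$ is the real phase space and
$\vol_\phi=dx\,d\xi$.

\begin{thm}\label{thm:obstacle}
There exist $\tau_0>0$, a bounded open neighborhood $U$ of
$p^{-1}(\overline\Omega)$, a continuous function $S:U\to[0,\tau_0]$, and weights
$\phi_\tau$, $0<\tau<\tau_0$, supported in a fixed compact set, with the
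following properties.
\begin{enumerate}
\item $S$ vanishes exactly where $b$ does. On $\{0<S<\tau_0\}$ it is of class
$\mathcal C^{2n+3}$ and has no critical point, and there
\begin{equation}\label{Sexp}
 S=\frac{2\,|b|^3}{3\,|\{p,b\}|^2}+\mO(b^4).
\end{equation}
\item The function $(w,\tau)\mapsto\phi_\tau(w)$ is of class $\mathcal C^1$. We
have $0\leq\phi_\tau\leq\tau$, $\phi_\tau'=\mO(\tau^{2/3})$,
$\phi_\tau''=\mO(\tau^{1/3})$ and $p_{\phi_\tau}^{-1}(\overline\Omega)\subset U$.
\item The restriction of $\phi_\tau$ to $\{S\leq\tau\}$ is of class
$\mathcal C^3$ up to the boundary, and
\begin{equation}\label{obstacle}
 \begin{cases}
  \phi_\tau=\tau &\text{on }\{S\geq\tau,\ b>0\},\\
  b_{\phi_\tau}=0 &\text{on }\{S<\tau\},\\
  \phi_\tau=0 &\text{on }\{S\geq\tau,\ b<0\}.
 \end{cases}
\end{equation}
\end{enumerate}
\end{thm}

We write $\Lambda_\tau:=\Lambda_{\phi_\tau}$. Over $U$, this manifold is obtained
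by cutting the layer $\{S<\tau\}$ out of the real phase space and replacing it
with a complex layer on which $p$ and $\overline p$ Poisson commute. The function
$S$ is a tunneling action. It equals $|\Ima\int\xi\cdot dx|$ along a path in the
complex energy surface which joins the two sides of the layer; see Remark
\ref{rem:action}.

\subsection{Exponentially small singular values}
Let $t_1(z)\leq t_2(z)\leq\dots$ be the singular values of $P_h-z$, and put
\[
 \cN_h(z,\tau):=(2\pi h)^{n-1}\,\#\{j:\ t_j(z)\leq\e^{-\tau/h}\}.
\]
For every $z\in\Omega$, the set $Z_+(z):=p^{-1}(z)\cap\{b>0\}$ is a symplectic
manifold of dimension $2n-2$, possibly empty. We give it the measure
$|\sigma^{n-1}|/(n-1)!$, which is the counting measure when $n=1$, and we define
\[
 V(z,\tau):=\vol\{\rho\in Z_+(z):\ S(\rho)\geq\tau\}.
\]
For $\tau>0$ this is the volume of a compact subset of $Z_+(z)$, so it is finite.

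\begin{thm}\label{thm:sing}
For every $z\in\Omega$ and every $\tau\in\,]0,\tau_0[$,
\[
 V(z,\tau+0)\leq\liminf_{h\to0}\cN_h(z,\tau)
 \leq\limsup_{h\to0}\cN_h(z,\tau)\leq V(z,\tau).
\]
\end{thm}

In other words, the exponents $h\ln(1/t_j(z))$ which lie in $]0,\tau_0[$ are
distributed like the values of $S$ on $Z_+(z)$.

\subsection{Distribution of the eigenvalues}
Let $\Xi:=\sum_{z\in\sigma(P_h^\delta)}\delta_z$, where eigenvalues are counted
with their algebraic multiplicity. Let $\mu_\tau$ be the restriction to $\Omega$
of the image under $p$ of the symplectic volume of $\Lambda_\tau$:
\[
 \int\psi\,d\mu_\tau:=\int\psi(p_{\phi_\tau})\,d\vol_{\phi_\tau},
 \qquad\psi\in\mathcal C_0(\Omega).
\]
Our main result is the following.

\begin{thm}\label{thm:main}
Let $P_h^\delta$ be as in \eqref{Pdelta}, \eqref{delta}, with $0<\tau<\tau_0$.
For every compactly supported continuous function $\psi$ on $\Omega$ and every
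$\nu>0$ there exists $c>0$ such that, for $h$ small enough,
\begin{equation}\label{mainlaw}
 \Big|(2\pi h)^n\,\Xi(\psi)-\int\psi\,d\mu_\tau\Big|\leq\nu
 \quad\text{with probability }\geq1-\e^{-c/h}.
\end{equation}
On the event $\mathcal G$, any fixed compact subset of
$\Omega\setminus\supp\mu_\tau=\Omega\setminus p(\Lambda_\tau)$ is free of
eigenvalues for $h$ small enough. Furthermore, in $\mathcal D'(\Omega)$,
\begin{equation}\label{muV}
 \mu_\tau=p_*(dx\,d\xi)-\Delta_z\int_0^\tau V(z,s)\,ds .
\end{equation}
\end{thm}

In particular, $V$ and $\mu_\tau$ do not depend on the choices made in the
construction of $\phi_\tau$.

\subsection{Properties of the limiting distribution}
The set $\Omega_{\rm reg}$ of regular values of $p$ in $\Omega$ is open and of
full measure. For $z\in\Omega_{\rm reg}$ let $\cL_z=\delta_0(p-z)\,dx\,d\xi$ be
the Liouville measure on $p^{-1}(z)$.

\begin{prop}\label{prop:shape}
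\begin{enumerate}
\item The measure $\mu_\tau-p_*(1_{\{S\geq\tau\}}dx\,d\xi)$ on $\Omega$ is
non-negative and is carried by $p(\{S=\tau,\ b>0\})$. For $n=1$, this set is a
union of curves.
\item Let $n\geq2$. Locally uniformly in $z\in\Omega_{\rm reg}$, as $\tau\to0$,
\[
 V(z,\tau)=V_0(z)-\tau^{2/3}V_1(z)+\mO(\tau),
\]
where $V_0(z)=\vol Z_+(z)$ and
$V_1(z)=\frac12(\frac32)^{2/3}\int|\{p,b\}|^{4/3}\delta_0(b)\,d\cL_z$.
Consequently, in $\mathcal D'(\Omega_{\rm reg})$,
\[
 \mu_\tau=p_*(dx\,d\xi)-\tau\,\Delta V_0+\tfrac35\,\tau^{5/3}\Delta V_1
 +\mO(\tau^2).
\]
\end{enumerate}
\end{prop}

For $n=1$, the first point extends the three zones of \cite{Vo} to general
analytic symbols: the whole volume of the layer is sent onto curves. This happens
along every fold of $p$, including folds whose image lies in the interior of
$\Sigma$. For $n\geq2$, the second point shows that the eigenvalues are
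rearranged in the bulk as well. For all small $\tau$ the usual Weyl law fails in
any given open subset of $\Omega_{\rm reg}$ on which $V_0$ is not harmonic. If
one inserts the symbol of the $\db$ operator into $V_1$, one finds the
coefficient obtained in \cite{HSV}.

\subsection{Example: $-h^2\Delta+i|x|^2$}
Here $b=-4x\cdot\xi$ and $|\{p,b\}|=8|p|$, so every
$\Omega\Subset\C\setminus\{0\}$ is allowed. Take $n=2$ and $z=X+iY$ with $X,Y>0$.
The Weyl density is $\pi^2$. The manifold $Z_+(z)$ is symplectomorphic to the
bundle of covectors of length less than $\sqrt X$ over a circle of radius
$\sqrt Y$, so $V_0=4\pi\sqrt{XY}$. Hence, as distributions in the open quadrant,
\[
 \mu_\tau=\Big(\pi^2+\pi\tau\,\frac{X^2+Y^2}{(XY)^{3/2}}\Big)L(dz)
 +\mO(\tau^{5/3}).
\]

\section{Poisson bracket and symplectic volume on $\Lambda_\phi$}\label{sec:geom}
Let $G_{jk}=\partial_j\db_k\Psi$, let $(G^{kj})$ be the inverse matrix, and put
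$\langle f,g\rangle=\sum G^{kj}\partial_jf\,\db_kg$. Then
$\{f,g\}_\phi=i(\langle g,f\rangle-\langle f,g\rangle)$. Write
$a:=p'_v(w,\partial\Psi(w))$, and evaluate $p'_w$ at the same point. We have
\begin{equation}\label{dp}
 \partial_jp_\phi=p'_{w_j}+2\sum_l a_l\,\partial_j\partial_l\phi,\qquad
 \db_kp_\phi=\sum_l a_lG_{lk}.
\end{equation}

\begin{lem}\label{lem:B}
We have $b_\phi=\mathcal B(w,\phi',\phi'')$, where $\mathcal B(w,\eta,W)$ is
smooth for small $(\eta,W)$ and non-decreasing in the real symmetric matrix $W$.
Moreover,
\[
 \mathcal B(w,0,0)=b(w),\qquad
 \partial_W\mathcal B(w,0,0)\,W=W(H_p,\overline{H_p}),
\]
where $H_p=\{p,\cdot\}$ is the Hamilton field on the real phase space.
\end{lem}
\begin{proof}
We have $2b_\phi=\langle\overline{p_\phi},p_\phi\rangle
-\langle p_\phi,\overline{p_\phi}\rangle$, which gives the smoothness. By
\eqref{dp}, the first term is $\sum G_{jk}a_j\overline a_k$. Completing the
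square,
\[
 -\langle p_\phi,\overline{p_\phi}\rangle
 =\min_{c\in\C^n}\Big(\sum G_{jk}c_j\overline c_k
 +2\Rea\,c\cdot\partial p_\phi\Big).
\]
With $Z_c=a\cdot\partial+\overline c\cdot\db$, and using \eqref{dp} again, we
obtain
\[
 b_\phi=\min_{c\in\C^n}\Big(\tfrac12|a|^2+\tfrac12|c|^2+\Rea\,c\cdot p'_w
 +\phi''(Z_c,\overline{Z_c})\Big).
\]
The last term equals
$\phi''(\Rea Z_c,\Rea Z_c)+\phi''(\Ima Z_c,\Ima Z_c)$, and $a$, $p'_w$ do not
involve $\phi''$. This proves the monotonicity. When $\phi'=0$ and $\phi''=0$,
the minimum is non-degenerate and is attained at $\overline c=-p'_w$, where
$Z_c=-iH_p$. This gives the derivative.
\end{proof}

The next formula is a version of the first variation formula of \cite{MeSj}.

\begin{lem}\label{lem:var}
Let $s\mapsto\phi=\phi_s$ be a $\mathcal C^1$ family of smooth weights with
supports in a fixed compact set, and let $\psi\in\mathcal C_0^\infty(\C)$. Then
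\[
 \frac d{ds}\int\psi(p_\phi)\,d\vol_\phi
 =-\int\dot\phi\;b_\phi\,(\Delta\psi)(p_\phi)\,d\vol_\phi .
\]
\end{lem}
\begin{proof}
Put $f=p_\phi$. By \eqref{dp}, $\dot f=2a\cdot\partial\dot\phi
=2\langle\dot\phi,f\rangle$, and the conjugate of this is
$2\langle\overline f,\dot\phi\rangle$. The logarithmic derivative of $\vol_\phi$
is $2\sum G^{kj}\partial_j\db_k\dot\phi$. Since $\sum_k\db_k(G^{kj}\det G)=0$, its
contribution is $-2\int\langle\dot\phi,\psi(f)\rangle\,d\vol_\phi$. The terms
containing $\partial_z\psi$ cancel, and there remains
\[
 \frac2i\int(\partial_{\overline z}\psi)(f)\,
 \{\dot\phi,\overline f\}_\phi\,d\vol_\phi
 =-\frac2i\int\dot\phi\,(\partial_z\partial_{\overline z}\psi)(f)\,
 \{f,\overline f\}_\phi\,d\vol_\phi .\qedhere
\]
\end{proof}

\section{The free boundary problem}\label{sec:fb}
The linearization of $b_\phi=0$ is elliptic in at most two of the $2n$
directions, so elliptic regularity is not available. We use the level sets of
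$\phi$ as unknowns. This fixes the free boundary and leads to an equation which
can be solved by energy estimates alone.

\subsection{A degenerate elliptic equation}
Let $\mathbb T^d$ be a flat torus and let $M=\mathbb T^d_y\times[-1,1]_t$. We
consider real operators $\cF_\gamma[u]=\cF_\gamma(y,t,u,\partial u,\partial^2u)$,
where $\partial$ stands for all derivatives in $(y,t)$. The function $\cF$ is
assumed to be smooth in all its arguments, including $\gamma$, when $\gamma$ and
the jet $J=(u,\partial u,\partial^2u)$ are small.

\begin{prop}\label{prop:pde}
Assume that
\begin{equation}\label{F0}
 \cF_0[u]=t+u-\frac t{(1+u_t)^2}-\frac{(1-t^2)\,u_{tt}}{2(1+u_t)^3},
\end{equation}
and that the symmetric matrix $A^{ij}=-\partial\cF_\gamma/\partial u_{ij}$ is
non-negative and vanishes at $t=\pm1$. Let $k$ be large and let $r>0$ be small
enough. Then, for $|\gamma|$ small enough, the equation $\cF_\gamma[u]=0$ has a
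solution with $\|u\|_{H^k(M)}\leq r$.
\end{prop}
\begin{proof}
We follow Kato's method for locally coercive equations \cite{Ka}. Put
\[
 (u,u')_k=\sum_{|\alpha|\leq k}\int_M\partial^\alpha u\,\partial^\alpha u',\qquad
 \|u\|_k^2=(u,u)_k,\qquad
 |u|_k^2=\sum_{|\alpha|\leq k}\int_{\partial M}|\partial^\alpha u|^2 .
\]

\noindent\textbf{Step I } We show that $(\cF_\gamma[u],u)_k>0$ for every smooth
$u$ with $\|u\|_k=r$, provided that $|\gamma|\ll r\ll1$. The linearization of
$\cF_0$ at $0$ is $\mathcal Au=-\frac12\partial_t^2((1-t^2)u)$. Write
$\cF_\gamma=\mathcal A+\mathcal R$. Then $\mathcal R$ is the sum of $\gamma$
times a smooth function and of a smooth function which vanishes to second order
at $J=0$.

Let $|\alpha|\leq k$, let $j$ be the number of $t$-derivatives in
$\partial^\alpha$, and put $f=\partial^\alpha u$. We have
\[
 2\partial^\alpha\mathcal Au=-(1-t^2)f_{tt}+(2j+4)tf_t+(j+1)(j+2)f .
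\]
Integration by parts gives
\begin{equation}\label{en1}
 2\int_Mf\,\partial^\alpha\mathcal Au
 =\int_M(1-t^2)f_t^2+(j+1)\int_{\partial M}f^2+(j+1)^2\int_Mf^2 .
\end{equation}
Next, let $B^{il}=-\partial\mathcal R/\partial u_{il}$ and
$c^i=\partial\mathcal R/\partial u_i$, evaluated along $u$. As functions on $M$,
they are $\mO(|\gamma|+r)$ in $\mathcal C^2$. With summation over repeated
indices, the chain rule gives
\begin{equation}\label{en2}
 \partial^\alpha\mathcal R[u]=-B^{il}f_{il}+c^if_i
 -\sum_s\alpha_s(\partial_sB^{il})\,(\partial^{\alpha-e_s}u)_{il}+g_\alpha,
 \qquad\|g_\alpha\|_{L^2}\leq C(|\gamma|+r^2).
\end{equation}
Indeed, the displayed terms include all those which contain a derivative of $u$
of order greater than $k$. Each remaining term is a derivative of $\mathcal R$
times a product of derivatives of $u$ of order at most $k$. For large $k$, the
Sobolev embedding shows that all of these factors except possibly one are
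$\mO(r)$ in $L^\infty$. If there is only one factor, its coefficient is
$\mO(|\gamma|+r)$. If there is none, the term is $\mO(|\gamma|+r^2)$.

We multiply \eqref{en2} by $f$ and integrate. Since $B=0$ on $\partial M$,
\[
 -\int_MB^{il}f_{il}f=\int_MB^{il}f_if_l+\int_M(\partial_iB^{il})f_lf .
\]
The products $f_lf=\frac12\partial_l(f^2)$ are derivatives of quadratic
expressions in derivatives of $u$ of order at most $k$. So are the products
coming from the third term of \eqref{en2}: with $F=\partial^{\alpha-e_s}u$ we have
$f=F_s$ and
\[
 2F_{il}F_s=\partial_i(F_lF_s)+\partial_l(F_iF_s)-\partial_s(F_iF_l).
\]
After one more integration by parts, all these terms are bounded by
$C(|\gamma|+r)(\|u\|_k^2+|u|_k^2)$. Finally,
$\frac12(1-t^2)f_t^2+B^{il}f_if_l=A^{il}f_if_l\geq0$. Together with \eqref{en1},
this yields
\[
 (\cF_\gamma[u],u)_k\geq\big(\tfrac12-C(|\gamma|+r)\big)\big(r^2+|u|_k^2\big)
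 -C(|\gamma|+r^2)\,r>0 .
\]

\noindent\textbf{Step II } The embedding $H^k\subset L^2$ is compact. Hence $H^k$
has an orthonormal basis $(v_j)$ such that
$(\cdot,v_j)_k=\lambda_j(\cdot,v_j)_{L^2}$ with $\lambda_j>0$. The $v_j$ are
smooth, because they are trigonometric polynomials in $y$ whose coefficients
solve ordinary differential equations in $t$ with constant coefficients. By Step
I and Brouwer's theorem, there is $u_l\in\operatorname{span}(v_1,\dots,v_l)$ with
$\|u_l\|_k\leq r$ and $(\cF_\gamma[u_l],v_j)_k=0$ for $j\leq l$. Thus
$(\cF_\gamma[u_l],v_j)_{L^2}=0$ for $j\leq l$. A subsequence of $(u_l)$ converges
weakly in $H^k$ and strongly in $\mathcal C^2$, and its limit is a solution.
\end{proof}

\subsection{Construction of the weights}
\begin{proof}[Proof of Theorem \ref{thm:obstacle}]
Choose bounded open sets with $p^{-1}(\overline\Omega)\subset U\Subset U'$ such
that $\{p,b\}\neq0$ on $\overline{U'}\cap\{b=0\}$. Let
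$\chi\in\mathcal C_0^\infty(\{\{p,b\}\neq0\};[0,1])$ be equal to $1$ near this
compact set. We regard a large cube containing $\overline{U'}\cup\supp\chi$ as
part of a torus, and we choose a smooth $\lambda>0$ on that torus with
\[
 \lambda^3=\tfrac32\,|\{p,b\}|^2\quad\text{near }\supp\chi .
\]
Let $\Theta(t)=(2+3t-t^3)/4$. Then $\Theta(-1)=0$, $\Theta(1)=1$ and
$\Theta'=\frac34(1-t^2)$.

\smallskip
\noindent\textbf{Step I } Put $\tau=\eps^3$. In the layer we look for $\phi$ of
the form $\phi(w)=\eps^3\Theta(t(w))$, where $t(w)\in[-1,1]$ is defined
implicitly by
\begin{equation}\label{implicit}
 b(w)=\eps\,Y(w,t),\qquad Y(w,t):=\lambda(w)\,(t+u(w,t)).
\end{equation}
Differentiating \eqref{implicit} twice, we find
\begin{equation}\label{phider}
 \eps\,t'=\zeta,\qquad\phi'=\eps^2\Theta'(t)\,\zeta,\qquad\phi''=\eps W,
\end{equation}
where $\zeta:=(b'-\eps Y'_w)/Y_t$ and, for $X\in\R^{2n}$,
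\[
 W(X,X):=\Theta''(t)(\zeta\cdot X)^2
 +\frac{\Theta'(t)}{Y_t}\Big(\eps\,b''(X,X)-Y''(\widehat X,\widehat X)\Big).
\]
Here $\widehat X=(\eps X,\zeta\cdot X)$, and $Y''$ is the Hessian in $(w,t)$. By
Lemma \ref{lem:B} and \eqref{implicit}, $b_\phi(w)$ is the value at $(w,t(w))$ of
$\eps\lambda\,\mathcal H_\eps[u]$, where
\[
 \mathcal H_\eps[u]:=t+u+
 \frac{\mathcal B(w,\eps^2\Theta'\zeta,\eps W)-\mathcal B(w,0,0)}{\eps\lambda}.
\]
We now treat $w$ and $t$ as independent variables. The operator
$\mathcal H_\eps$ is smooth across $\eps=0$. At $\eps=0$ we have
\[
 W=\Big(\Theta''-\frac{\Theta'u_{tt}}{1+u_t}\Big)
 \frac{b'\otimes b'}{\lambda^2(1+u_t)^2},\qquad
 (b'\otimes b')(H_p,\overline{H_p})=|\{p,b\}|^2 .
\]
By Lemma \ref{lem:B} and the choice of $\lambda$, the operator $\mathcal H_0$
therefore coincides with \eqref{F0} over $\supp\chi$. The second derivatives of
$u$ enter only through the term
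$-\lambda\Theta'Y_t^{-1}u''(\widehat X,\widehat X)$ of $W$. Moreover,
$W\mapsto\eps^{-1}\mathcal B(w,\eta,\eps W)$ is non-decreasing for either sign of
$\eps$. Hence $\mathcal H_\eps$ is non-increasing in $u''$, and it does not
depend on $u''$ at $t=\pm1$.

\smallskip
\noindent\textbf{Step II } To obtain regularity in $\eps$, we let $u$ depend on
one more variable $\theta\in\R/2\pi\mathbb Z$ and put $\eps=\gamma\sin\theta$.
With $y=(w,\theta)$, the operator
\[
 \cF_\gamma:=\chi\,\mathcal H_{\gamma\sin\theta}+(1-\chi)\,\cF_0
\]
satisfies the assumptions of Proposition \ref{prop:pde}. We fix $k$ large, then
$r$ and $\gamma>0$ small, and restrict the solution to $|\theta|\leq\pi/6$. This
gives a function $u(w,t;\eps)$ of class $\mathcal C^{2n+3}$ for
$|\eps|\leq\gamma/2$. It satisfies $|u|,|u_t|\leq1/2$, and
$\mathcal H_\eps[u]=0$ where $\chi=1$.

We claim that $u(w,t;0)=0$. Indeed, $\cF_0[u]=0$ at $\eps=0$. Fix $w$ and consider
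a maximum of $u$ in $t$. If it is interior, then $u_t=0$ and
$u=\frac12(1-t^2)u_{tt}\leq0$ there. If it lies at $t=\pm1$, then $\pm u_t\geq0$
and $u=\pm((1+u_t)^{-2}-1)\leq0$ there. Minima are treated in the same way.

\smallskip
\noindent\textbf{Step III } Let $0<\eps<\eps_0$ with $\eps_0$ small, and put
$\tau_0=\eps_0^3$. In $U'$ we set $\phi=\eps^3$ where $b\geq\eps Y(w,1;\eps)$,
and $\phi=0$ where $b\leq\eps Y(w,-1;\eps)$. In the layer between these two sets,
\eqref{implicit} has a unique solution $t$ because $Y_t>0$, and we set
$\phi=\eps^3\Theta(t)$. In the layer $b=\mO(\eps)$, so $\chi=1$ and $b_\phi=0$
there.

Since $\Theta'(\pm1)=0$, the function $\phi$ is of class $\mathcal C^1$ in
$(w,\eps)$ and of class $\mathcal C^{1,1}$ in $w$. By \eqref{phider},
$\phi'=\mO(\eps^2)$ and $\phi''=\mO(\eps)$. Let $\phi_\tau$ be the product of
$\phi$ with a fixed function in $\mathcal C_0^\infty(U';[0,1])$ which equals $1$
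on $U$. Then $p_{\phi_\tau}=p+\mO(\eps^2)$, and (2) follows.

Finally, $\partial_\eps(\pm\eps Y(w,\pm1;\eps))=\lambda+\mO(\eps)>0$. We may
therefore define $S=\eps^3$ on the sets $\{b=\eps Y(w,\pm1;\eps)\}$,
$0\leq\eps<\eps_0$, and $S=\tau_0$ on the rest of $U$. On these sets $|b'|$ is
bounded below, because $|\{p,b\}|$ is, and $\eps=|b|/\lambda+\mO(b^2)$. The
implicit function theorem now gives (1), and (3) holds by construction.
\end{proof}

Let $\Gamma_\pm:=\{S=\tau,\ \pm b>0\}$ be the two sides of the free boundary. On
them $\phi_\tau'=0$, so $p_{\phi_\tau}=p$ there.

\begin{lem}\label{lem:cross}
If $\tau_0$ is small enough, there is a $\mathcal C^1$ submersion
$\pi:\{S\leq\tau\}\cap p_{\phi_\tau}^{-1}(\Omega)\to\Gamma_+$ such that
$p_{\phi_\tau}=p\circ\pi$. Its restrictions to $\Gamma_+$ and $\Gamma_-$ are local
diffeomorphisms.
\end{lem}
\begin{proof}
On $\{S\leq\tau\}$ let $H=\{p_{\phi_\tau},\cdot\}_{\phi_\tau}$. This vector field
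is of class $\mathcal C^1$, and $H=H_p+\mO(\eps)$. It annihilates
$p_{\phi_\tau}$, and it annihilates $\overline{p_{\phi_\tau}}$ because
$b_{\phi_\tau}=0$. Hence $p_{\phi_\tau}$ is constant along the real vector field
$X=\Rea(\overline{\{p,b\}}\,H)$. By \eqref{phider},
\[
 Xt=\frac{|\{p,b\}|^2+\mO(\eps)}{\eps\,Y_t}\geq\frac1{C\eps}.
\]
The trajectories stay in the compact set
$p_{\phi_\tau}^{-1}(\overline\Omega)\subset U$. They therefore run from
$\Gamma_-$ to $\Gamma_+$, and they are transversal to both. Let $\pi$ send each
point to the endpoint of its trajectory.
\end{proof}

\begin{rem}\label{rem:action}
We have $\xi\cdot dx=-iv\cdot dw+dq_0$, where $q_0$ is a holomorphic quadratic
form with $\Ima q_0=|w|^2/2$ on the real phase space. On $\Lambda_\phi$ we have
$\Ima(-iv\cdot dw)=-d\Psi/2$. The trajectories above, lifted to $\Lambda_\tau$,
lie in a complex level set of $p$ and have real endpoints. Along them
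$\Ima\int\xi\cdot dx=-\tau$, which is the value of $-S$ at the endpoints.
\end{rem}

\section{Small singular values in weighted spaces}\label{sec:weighted}
In this section $\phi$ is a fixed \emph{smooth} weight, and constants may depend
on it.

\subsection{The operator in weighted spaces}
Put $\|u\|_\phi^2=\int|u|^2\e^{-\Psi/h}L(dw)$, and let $H_\phi$ be the Hilbert
space of entire functions for which this norm is finite. As a set, $H_\phi$ does
not depend on $\phi$. We drop the index $\phi$ from the norm until the end of
this section.

We recall some standard facts; see \cite[Chapter 13]{Zw}, \cite{HiSj} and
\cite[Section 3]{MeSj}. The Bargmann transform identifies $L^2(\R^n)$ unitarily
with $H_0$. It sends the Hermite functions to monomials, and it sends $H(m)$ to
$\mathcal D=\{u\in H_0:\|mu\|<\infty\}$. The operator becomes
\begin{equation}\label{contour}
 P_hu(w)=\frac1{(2\pi ih)^n}\iint\e^{(w-y)\cdot v/h}\,
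 p_h\Big(\frac{w+y}2,v\Big)u(y)\,dy\,dv .
\end{equation}
Since $p_h$ is holomorphic in a tube, the integral may be taken over the suitably
oriented contour
\[
 v=\partial\Psi\Big(\frac{w+y}2\Big)-c\,\frac{\overline{w-y}}{\langle w-y\rangle},
 \qquad y\in\C^n,
\]
where $c>0$ is small and fixed, and $c_0\ll c$. The symbols $w_j$ and $v_j$ give
the operators $w_j$ and $h\partial_j$.

We also use H\"ormander's theorem \cite[Lemma 4.4.1]{Ho2}. Suppose that the Levi
form of a smooth function $\varphi$ on $\C^n$ is at least $1/(Ch)$, and that
$\alpha$ is a $\db$-closed $(0,1)$-form in $L^2(\e^{-\varphi})$. Then
$\db r=\alpha$ has a solution with
$\int|r|^2\e^{-\varphi}\leq\mO(h)\int|\alpha|^2\e^{-\varphi}$.

From now on $A=P_h-z$ and $g=p_\phi-z$, and $A^*$ is the adjoint of $A$ in
$H_\phi$.

\begin{lem}\label{lem:basic}
Uniformly for $z\in\Omega$, for $u\in\mathcal D$ and for $\mu\in\{1,1/m\}$,
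\begin{gather}
 \|\mu(A-g)u\|\leq C\sqrt h\,\|\mu mu\|,\label{qm1}\\
 \|\mu\big(A-g-a\cdot(h\partial-\partial\Psi)\big)u\|\leq Ch\,\|\mu mu\|.
 \label{qm2}
\end{gather}
Moreover, on the domains of $A$ and $A^*$ respectively,
\begin{equation}\label{conc}
 \|m^{-1}gu\|\leq\|Au\|+C\sqrt h\,\|u\|,\qquad
 \|m^{-1}gu\|\leq C\|A^*u\|+C\sqrt h\,\|u\|.
\end{equation}
\end{lem}
\begin{proof}
The midpoint rule is exact for $|w|^2$. For $\phi$ its error is
$\mO(c_0)\min(|w-y|^2,|w-y|)$. Hence, on the contour,
\[
 \Rea\,(w-y)\cdot v-\tfrac12(\Psi(w)-\Psi(y))
 \leq-\frac c2\,\frac{|w-y|^2}{\langle w-y\rangle}.
\]
For fixed $w$, expand $p$ in \eqref{contour} at the point $(w,\partial\Psi(w))$,
to order $l=0$ or $l=1$. The Taylor polynomial contributes $p_\phi u$ if $l=0$,
and $p_\phi u+a\cdot(h\partial-\partial\Psi)u$ if $l=1$. After conjugation by
$\e^{-\Psi/2h}$, the remainder has a kernel bounded by
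\[
 Ch^{-n}m(w)\,\big(h+|w-y|^{l+1}\big)\,\langle w-y\rangle^{C}
 \exp\Big(-\frac{c\,|w-y|^2}{2h\langle w-y\rangle}\Big).
\]
Schur's lemma gives \eqref{qm1} and \eqref{qm2}. The first estimate in
\eqref{conc} follows from \eqref{qm1}.

For the second one, let $\|u\|=1$ and $X=\|m^{-1}gu\|$. We apply H\"ormander's
theorem with $\varphi=\Psi/h-2\ln m$ and $\alpha=u\,\db(\overline g/m^2)$. It
gives $r$ such that $\|mr\|\leq C\sqrt h$ and such that
$u_1:=\overline gm^{-2}u-r$ is entire. Then $\|mu_1\|\leq X+C\sqrt h$, so
$u_1\in\mathcal D$. Also $(gu_1|u)=X^2+\mO(\sqrt h)X$. On the other hand,
\eqref{qm1} gives $|(gu_1|u)|\leq(\|A^*u\|+C\sqrt h)\|mu_1\|$. Hence
$X^2\leq C(X+\sqrt h)(\|A^*u\|+\sqrt h)$, which proves the claim.
\end{proof}

Let $t_j^\phi$ be the singular values of $A$ in $H_\phi$, so that $t_j^0=t_j(z)$.
Since $A$ has index $0$, there are orthonormal bases $(e_j)$ and $(f_j)$ of
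$H_\phi$ with
\begin{equation}\label{svd}
 Ae_j=t_j^\phi f_j,\qquad A^*f_j=t_j^\phi e_j .
\end{equation}
Let $\cE_r^+$ and $\cE_r^-$ be the spaces spanned by the $e_j$ and by the $f_j$,
respectively, with $t_j^\phi\leq r$. Let $k(r)$ be their common dimension, and put
\begin{equation}\label{beta}
 \beta_r^\pm(w):=\sup\big\{|u(w)|^2\e^{-\Psi(w)/h}:\ u\in\cE_r^\pm,\
 \|u\|\leq1\big\}.
\end{equation}
This is also the sum of $|u(w)|^2\e^{-\Psi(w)/h}$ over an orthonormal basis of
$\cE_r^\pm$. In particular, $\int\beta_r^\pm\,L(dw)=k(r)$.

\subsection{The local model}
Fix $w_0\in\C^n$ and put $G(y)=\sum G_{jk}(w_0)y_j\overline y_k$. Let $\ell$ be a
holomorphic polynomial of degree at most $2$ such that
$\Psi(w)=2\Rea\ell(w)+G(w-w_0)+\mO(|w-w_0|^3)$. We rescale by
\[
 \widetilde u(y)=h^{n/2}(u\,\e^{-\ell/h})(w_0+\sqrt h\,y),\qquad
 \Psi_h(y)=h^{-1}(\Psi-2\Rea\ell)(w_0+\sqrt h\,y).
\]
Then $\|u\|^2=\int|\widetilde u|^2\e^{-\Psi_h}L(dy)$. Since $\phi''$ is small,
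$|y|^2/2\leq\Psi_h(y)\leq2|y|^2$ on all of $\C^n$. Moreover $\Psi_h\to G$ locally
in $\mathcal C^1$. The mean value inequality for $\widetilde u$ gives, uniformly
in $w_0$,
\begin{equation}\label{point}
 |u(w_0)|^2\e^{-\Psi(w_0)/h}\leq Ch^{-n}\|u\|^2,\qquad u\in H_\phi .
\end{equation}

For the rest of this section we assume that $z$ is a regular value of $p_\phi$.
Then $Z:=g^{-1}(0)$ is a compact manifold of codimension $2$, with Liouville
measure $\cL=\delta_0(g)\vol_\phi$. Let $w_0\in Z$. On the Fock space
$\mathfrak F$ of entire functions in $L^2(\e^{-G})$, consider
\[
 A_0:=\partial g(w_0)\cdot y+a(w_0)\cdot\partial_y ,
\]
with its maximal domain. By \eqref{dp}, this is the Weyl quantization, with
Planck constant $1$, of the real-linear form $g_0=dg(w_0):\C^n\to\C$ for the
symplectic form $\sigma_\phi(w_0)$. As for any linear combination of creation and
annihilation operators, the polynomials form a core. Define
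\[
 \kappa^+(y):=\sup\{|F(y)|^2\e^{-G(y)}:\ F\in\ker A_0,\ \|F\|_{\mathfrak F}\leq1\},
\]
and define $\kappa^-$ in the same way with $A_0^*$. Let $N_{w_0}$ be the
Euclidean normal plane of $Z$ at $w_0$, and let $d\Upsilon$ be the Euclidean
surface measure on $Z$.

\begin{lem}\label{lem:model}
We have
$\big(\int_{N_{w_0}}\kappa^\pm(y)\,dy\big)\,d\Upsilon(w_0)
=(2\pi)^{1-n}\,b_\phi^\pm\,d\cL$.
\end{lem}
\begin{proof}
Let $\Pi(\zeta)$ be the orthogonal projection onto $\ker(A_0+\zeta)$, and let
$F_0\in\mathfrak F$ be the normalized constant function. The Weyl translation by
$y$ sends $F_0$ to the normalized reproducing kernel at $y$, and it conjugates
$A_0$ to $A_0+g_0(y)$. Hence
\[
 \kappa^+(y)=\pi^{-n}\det G\;\|\Pi(g_0(y))F_0\|_{\mathfrak F}^2 .
\]
Put $b_0=b_\phi(w_0)$. The forms $\Rea g_0$ and $\Ima g_0$ are linearly
independent. By a metaplectic transformation, $A_0$ is therefore unitarily
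equivalent to $\sqrt{|b_0|}\,(x_1\pm\partial_{x_1})$ on $L^2(\R^n)$ if
$\pm b_0>0$, and to $x_1+ix_2$ if $b_0=0$. Thus $\Pi(\zeta)=0$ if $b_0\leq0$. If
$b_0>0$, then $\Pi(\zeta)$ projects onto a coherent state in the variable $x_1$,
and the usual resolution of the identity gives
$\int_\C\Pi(\zeta)L(d\zeta)=2\pi b_0$.

Let $J$ be the Jacobian of $g_0:N_{w_0}\to\C$. We obtain
$\int_{N_{w_0}}\kappa^+dy=2\pi^{1-n}b_0^+J^{-1}\det G$, whereas
$d\cL=2^nJ^{-1}\det G\,d\Upsilon$. This proves the formula for $\kappa^+$. For
$\kappa^-$, replace $g_0$ by $\overline{g_0}$.
\end{proof}

\subsection{Counting}
The rescaling argument below is adapted from Berman's proof of the local
holomorphic Morse inequalities \cite{Be}.

\begin{prop}\label{prop:count}
Let $z$ be a regular value of $p_\phi$.
\begin{enumerate}
\item For $\sqrt h\leq r\leq1/C$ we have $k(r)\leq Ch^{-n}r^2$.
\item There is a function $\eta=\eta(h)$ with $h\leq\eta=o(\sqrt h)$ such that
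\[
 (2\pi h)^{n-1}k(\eta)\longrightarrow\int b_\phi^+\,d\cL ,
\]
and such that, for every bounded continuous $\chi\geq0$,
\begin{equation}\label{localup}
 \limsup_{h\to0}\,(2\pi h)^{n-1}\int\chi\,\beta_\eta^\pm\,L(dw)
 \leq\int\chi\,b_\phi^\pm\,d\cL .
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{conc} and \eqref{point},
\begin{equation}\label{tight}
 \int m^{-2}|g|^2\beta_r^\pm\,L(dw)\leq C(r^2+h)\,k(r),\qquad
 \beta_r^\pm\leq Ch^{-n}.
\end{equation}
Also $|g|/m\geq\min(\operatorname{dist}(\cdot,Z),1)/C$. So at least half of the
mass of $\beta_r^+$ lies within distance $\mO(r)$ of $Z$, in a set of measure
$\mO(r^2)$. This proves (1).

Fix $w_0\in Z$. For a polynomial $F$, let $u_F\in\mathcal D$ be defined by
$\widetilde{u_F}=F$. Under the rescaling, the operator
$h^{-1/2}(g+a\cdot(h\partial-\partial\Psi))$ becomes
\begin{equation}\label{resc}
 h^{-1/2}g(w_0+\sqrt h\,y)+a(w_0+\sqrt h\,y)\cdot(\partial_y-\partial\Psi_h).
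\end{equation}
Its coefficients are polynomially bounded, uniformly in $h$. They converge
locally uniformly to those of $A_0$, because the terms in $\overline y$ cancel by
\eqref{dp}. By \eqref{qm2} and dominated convergence,
\begin{equation}\label{lift}
 \|u_F\|\to\|F\|_{\mathfrak F},\qquad\|h^{-1/2}Au_F-u_{A_0F}\|\to0 .
\end{equation}

\noindent\textbf{Upper bound } Let $\eta=o(\sqrt h)$ be arbitrary, and let
$u_h\in\cE_\eta^\pm$ with $\|u_h\|\leq1$. Along a subsequence, $\widetilde{u_h}$
converges locally uniformly to an entire function $F_\infty$, and
$\|F_\infty\|_{\mathfrak F}\leq1$ by Fatou's lemma.

For the sign $+$ we have $\|Au_h\|=o(\sqrt h)$. Then \eqref{qm2} with $\mu=1/m$
and \eqref{resc} give $A_0F_\infty=0$. For the sign $-$, the bound
$\Psi_h\geq|y|^2/2$ and \eqref{lift} give, for every polynomial $F$,
\[
 (F_\infty|A_0F)_{\mathfrak F}=\lim\,(u_h|u_{A_0F})
 =\lim h^{-1/2}(A^*u_h|u_F)=0 ,
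\]
so $A_0^*F_\infty=0$. Choosing $u_h$ extremal in \eqref{beta}, we conclude that
\[
 \limsup_{h\to0}h^n\beta_\eta^\pm(w_0+\sqrt h\,y)\leq\kappa^\pm(y)
 \quad\text{for every }y .
\]
We integrate over the tube
$\{w_0+\sqrt h\,y:\ w_0\in Z,\ y\in N_{w_0},\ |y|\leq R\}$, in which
$L(dw)=h(1+o(1))\,dy\,d\Upsilon(w_0)$. The functions $h^n\beta_\eta^\pm$ are
uniformly bounded. By Fatou's lemma and Lemma \ref{lem:model}, the tube
contributes at most the right hand side of \eqref{localup}. By \eqref{tight} and
(1), its complement contributes $\mO(R^{-2})$. Letting $R\to\infty$ proves
\eqref{localup}.

\smallskip
\noindent\textbf{Lower bound } Fix $\nu>0$, and let $\Pi_\nu$ be the orthogonal
projection onto $\cE^+_{\nu\sqrt h}$. Let $F\in\ker A_0$ have norm $1$, and
choose polynomials $F_l\to F$ with $A_0F_l\to0$ in $\mathfrak F$. By
\eqref{lift},
\[
 \limsup_{h\to0}\|(1-\Pi_\nu)u_{F_l}\|\leq\nu^{-1}\|A_0F_l\|_{\mathfrak F}.
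\]
We test \eqref{beta} with $\Pi_\nu u_{F_l}$ and apply \eqref{point} to
$(1-\Pi_\nu)u_{F_l}$. Letting $h\to0$, then $l\to\infty$, and taking the supremum
over $F$, we get
\[
 \liminf_{h\to0}h^n\beta^+_{\nu\sqrt h}(w_0+\sqrt h\,y)\geq\kappa^+(y).
\]
Fatou's lemma and Lemma \ref{lem:model} give
$\liminf(2\pi h)^{n-1}k(\nu\sqrt h)\geq\int b_\phi^+d\cL$. This remains true for
some $\nu=\nu(h)\geq\sqrt h$ which tends to $0$ slowly enough. We put
$\eta=\nu(h)\sqrt h$ and conclude by \eqref{localup} with $\chi=1$.
\end{proof}

\section{Tunneling}\label{sec:tunnel}
\subsection{Removing the weight}
If $0\leq\phi\leq\tau$, then $\|u\|_\phi\leq\|u\|_0\leq\e^{\tau/h}\|u\|_\phi$. The
min--max principle gives
\begin{equation}\label{minmax}
 t_j^\phi\leq\e^{\tau/h}\,t_j^0 .
\end{equation}
We will show that this is almost an equality for most small singular values,
provided that the $e_j$ live where $\phi=\tau$ and the $f_j$ live where $\phi=0$.
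The following convexity inequality allows us to do so without exponentially
precise information on these vectors.

\begin{lem}\label{lem:convex}
Assume that $A$ is invertible. Let $K$ be the positive operator on $H_\phi$ with
$(Ku|u)_\phi=\|u\|_0^2$, and put $T=\frac12\ln K$. Then, for every $k$,
\[
 \sum_{j\leq k}\ln\frac{t_j^\phi}{t_j^0}\geq
 \sum_{j\leq k}\big((Te_j|e_j)_\phi-(Tf_j|f_j)_\phi\big).
\]
\end{lem}
\begin{proof}
On the $k$-th exterior power of $H_\phi$, let $\mathbf R=\wedge^kA^{-1}$, and let
$\mathbf T$ be the bounded selfadjoint operator defined by
$\e^{s\mathbf T}=\wedge^k\e^{sT}$. By the three lines theorem,
\[
 \vartheta(s):=\ln\|\e^{s\mathbf T}\,\mathbf R\,\e^{-s\mathbf T}\|
\]
is convex on $\R$. We have $\vartheta(0)=-\sum_{j\leq k}\ln t_j^\phi$. Since
$\e^T:H_0\to H_\phi$ is unitary, we also have
$\vartheta(1)=-\sum_{j\leq k}\ln t_j^0$.

Put $\mathbf e=e_1\wedge\dots\wedge e_k$ and
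$\mathbf f=f_1\wedge\dots\wedge f_k$. By \eqref{svd},
$\mathbf R\mathbf f=\|\mathbf R\|\mathbf e$ and
$\mathbf R^*\mathbf e=\|\mathbf R\|\mathbf f$. Therefore, as $s\to0$,
\[
 \vartheta(s)\geq\ln|(\mathbf R\,\e^{-s\mathbf T}\mathbf f\,|\,
 \e^{s\mathbf T}\mathbf e)|
 =\vartheta(0)+s\big((\mathbf T\mathbf e|\mathbf e)
 -(\mathbf T\mathbf f|\mathbf f)\big)+\mO(s^2).
\]
By convexity, $\vartheta(1)-\vartheta(0)\geq
(\mathbf T\mathbf e|\mathbf e)-(\mathbf T\mathbf f|\mathbf f)$, which is the
claim.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $\phi$ be a smooth weight with $0\leq\phi\leq\tau$, and let $z\in\Omega$ be a
regular value of $p_\phi$. Put
\[
 M(\phi)=\int b_\phi^+\,d\cL,\qquad
 M'(\phi)=\int_{\{\phi<\tau\}}b_\phi^+\,d\cL+\int_{\supp\phi}b_\phi^-\,d\cL .
\]
Then
\begin{align*}
 \limsup_{h\to0}\cN_h(z,\tau')&\leq M(\phi)&&\text{for }\tau'>\tau,\\
 \liminf_{h\to0}\cN_h(z,\tau')&\geq M(\phi)-\frac{4\tau}{\tau-\tau'}\,M'(\phi)
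 &&\text{for }0<\tau'<\tau .
\end{align*}
\end{prop}
\begin{proof}
Let $k=k(\eta)$ be as in Proposition \ref{prop:count}. If $\tau'>\tau$ and
$t_j^0\leq\e^{-\tau'/h}$, then $t_j^\phi\leq h\leq\eta$ for small $h$, by
\eqref{minmax}. This proves the first bound.

For the second bound we may assume that $A$ is invertible. Indeed, this can be
arranged by adding to $P_h$ a constant of size at most $\e^{-1/h^2}$, which
changes the $t_j^0$ by at most the same amount, and the asserted bound is
continuous in $\tau'$. Let $k'$ be the number of $j\leq k$ with
$t_j^0>\e^{-\tau'/h}$. For these $j$ we have $h\ln(t_j^\phi/t_j^0)\leq\tau'$,
since $t_j^\phi\leq1$. For the others we have $h\ln(t_j^\phi/t_j^0)\leq\tau$, by
\eqref{minmax}. Lemma \ref{lem:convex} then gives
\begin{equation}\label{kprime}
 (\tau-\tau')\,k'\leq\sum_{j\leq k}((\tau-hT)e_j|e_j)_\phi
 +\sum_{j\leq k}(hTf_j|f_j)_\phi .
\end{equation}

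The operator $K$ is the compression to $H_\phi$ of multiplication by
$\e^{2\phi/h}$. Hence $0\leq hT\leq\tau$. The logarithm is operator concave, so
the logarithm of a compression dominates the compression of the logarithm
(Jensen's operator inequality \cite{HP}). Thus
$(hTu|u)_\phi\geq(\phi u|u)_\phi$, and the first sum in \eqref{kprime} is at most
$\int(\tau-\phi)\beta_\eta^+L(dw)$.

For the second sum, let
$\chi\in\mathcal C_0^\infty(\C^n\setminus\supp\phi;[0,1])$, and let $u\in H_\phi$
with $\|u\|_\phi=1$. The two weights agree on $\supp\chi$. H\"ormander's theorem
for $\varphi=|w|^2/h$ therefore gives $r$ with $\db r=u\,\db\chi$ and
$\|r\|_0\leq C\sqrt h$. The function $u_1=\chi u-r$ is entire and satisfies
\[
 \|u_1\|_0\leq2,\qquad\|u-u_1\|_\phi\leq\|(1-\chi)u\|_\phi+C\sqrt h .
\]
Since $0\leq T\leq K$ and $hT\leq\tau$, we get
\[
 (hTu|u)_\phi\leq2h\|u_1\|_0^2+2\tau\|u-u_1\|_\phi^2
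 \leq4\tau\|(1-\chi)u\|_\phi^2+\mO(h).
\]
So the second sum is at most $4\tau\int(1-\chi)^2\beta_\eta^-L(dw)+\mO(hk)$.

We insert these bounds in \eqref{kprime}, apply \eqref{localup}, and let $\chi$
increase to the indicator function of $\C^n\setminus\supp\phi$. This yields
\[
 (\tau-\tau')\limsup_{h\to0}(2\pi h)^{n-1}k'\leq4\tau M'(\phi).
\]
At least $k-k'$ of the $t_j^0$ are at most $\e^{-\tau'/h}$, so the second bound
follows.
\end{proof}

\subsection{The Weyl law for the singular values}
\begin{proof}[Proof of Theorem \ref{thm:sing}]
Fix $z\in\Omega$. By Sard's theorem, almost every $\tau\in\,]0,\tau_0[$ is a
regular value of $S|_{Z_+(z)}$. For $n=1$ this means that $\tau$ is not a value.
Fix such a $\tau$, and write $\phi=\phi_\tau$ and
$\Gamma=\Gamma_+\cup\Gamma_-$.

The differentials of $\Rea p$, $\Ima p$ and $S$ are independent along
$Z_+(z)\cap\Gamma_+$, so $z$ is a regular value of $p|_{\Gamma_+}$. By Lemma
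\ref{lem:cross}, it is also a regular value of $p|_{\Gamma_-}$, and of $p_\phi$
on $\{S<\tau\}$. On $\{S>\tau\}$ the map $p_\phi=p$ is a submersion, because
$b\neq0$ there.

Let $\phi^\nu$ be the convolution of $\phi$ with a non-negative mollifier
supported in a ball of radius $\nu$. It is a smooth weight with
$0\leq\phi^\nu\leq\tau$. As $\nu\to0$ we have $p_{\phi^\nu}\to p_\phi$ uniformly.
So the sets $p_{\phi^\nu}^{-1}(z)$ lie in any given neighborhood of
$p_\phi^{-1}(z)$ for small $\nu$, and $b_{\phi^\nu}$ is uniformly bounded on them.
We claim that $z$ is a regular value of $p_{\phi^\nu}$ for small $\nu$, and that
\begin{equation}\label{Mlim}
 M(\phi^\nu)\to V(z,\tau),\qquad M'(\phi^\nu)\to0 .
\end{equation}

Consider first a point $w_0\in\Gamma\cap p^{-1}(z)$; there is none if $n=1$.
Choose $\mathcal C^1$ coordinates $(y',y'',s)\in\R^2\times\R^{2n-3}\times\R$ near
$w_0$ such that $\Gamma=\{s=0\}$ and $\partial_{y'}p(w_0)$ is invertible. Since
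$\phi'=0$ on $\Gamma$, both one-sided limits of $\phi''$ at $w_0$ annihilate
$T_{w_0}\Gamma$. Hence $\partial_{y'}p_{\phi^\nu}$ is as close to
$\partial_{y'}p(w_0)$ as we like on a sufficiently small coordinate box, for all
small $\nu$. In this box $p_{\phi^\nu}$ is a submersion, and it is injective in
$y'$ for fixed $(y'',s)$. The Liouville measure of $p_{\phi^\nu}^{-1}(z)$ is thus
at most $C\,dy''ds$ there. By compactness, the part of $p_{\phi^\nu}^{-1}(z)$
within a small distance $d$ of $\Gamma$ has Liouville measure $\mO(d)$, uniformly
for small $\nu$.

At distance at least $d$ from $\Gamma$ we have $\phi^\nu\to\phi$ in
$\mathcal C^2$ near $p_\phi^{-1}(z)$. So $z$ is a regular value there too, and the
Liouville measures have bounded mass as $\nu\to0$. On the part contained in
$\{S<\tau\}$, we have $b_{\phi^\nu}\to0$ uniformly by \eqref{obstacle}. On the
part contained in $\{S>\tau\}$, the function $\phi^\nu$ is locally equal to $\tau$
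if $b>0$ and to $0$ if $b<0$, so this part does not contribute to $M'$. Finally,
$b\,d\cL_z$ is the symplectic measure of $Z_+(z)$, because
\begin{equation}\label{liou}
 d\Rea p\wedge d\Ima p\wedge\frac{\sigma^{n-1}}{(n-1)!}
 =\pm\,b\,\frac{\sigma^n}{n!}.
\end{equation}
Letting $\nu\to0$ and then $d\to0$, we obtain \eqref{Mlim}.

Proposition \ref{prop:transfer} now shows that
$\limsup\cN_h(z,\tau')\leq V(z,\tau)$ for $\tau'>\tau$, and that
$\liminf\cN_h(z,\tau')\geq V(z,\tau)$ for $\tau'<\tau$. It remains to fix $\tau'$
and to let $\tau$ tend to $\tau'$ from either side through regular values.
\end{proof}

\section{The determinant of the perturbed operator}\label{sec:det}
In this section $\phi=0$. We use a relative determinant, as in \cite{HaSj}. Pick
$z_0\notin\Sigma$ and a disc centered at $z_0$ which contains
$\overline\Omega$. Pushing the values of $p$ radially out of this disc, we obtain
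a symbol $\widetilde p$ such that $\widetilde p-p\in\mathcal C_0^\infty(\R^{2n})$
and $|\widetilde p-z|\geq m/C$ for $z\in\overline\Omega$. Put
$\widetilde P=P_h+(\widetilde p-p)^w$. For small $h$ and $z\in\Omega$, the inverse
$(\widetilde P-z)^{-1}$ exists and is a uniformly bounded pseudodifferential
operator. The function
\[
 D^\delta(z):=\det\big((P_h^\delta-z)(\widetilde P-z)^{-1}\big)
\]
is holomorphic in $\Omega$. On $\mathcal G$, its zeros are the eigenvalues of
$P_h^\delta$, with the same multiplicities \cite[Chapter IV]{GK}. Define
\begin{gather*}
 u_h(z):=(2\pi h)^n\ln|D^\delta(z)|,\\
 I_0(z):=\iint\ln\Big|\frac{p-z}{\widetilde p-z}\Big|\,dx\,d\xi,\qquad
 I_\tau(z):=I_0(z)-2\pi\int_0^\tau V(z,s)\,ds .
\end{gather*}

\begin{prop}\label{prop:det}
On $\mathcal G$ we have $u_h\leq C$ in $\Omega$. Let $z\in\Omega_{\rm reg}$ and
$\nu>0$. For small $h$ we have $u_h(z)\leq I_\tau(z)+\nu$ on $\mathcal G$, and
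$u_h(z)\geq I_\tau(z)-\nu$ with probability at least $1-\e^{-c/h}$, where
$c=c(z,\nu)>0$.
\end{prop}
\begin{proof}
The first statement follows from $\ln|\det(1+X)|\leq\|X\|_{\rm tr}$. Fix
$z\in\Omega_{\rm reg}$ and let $k=k(\sqrt h)$. By Proposition \ref{prop:count},
$k=\mO(h^{1-n})$. With the vectors of \eqref{svd}, define
\[
 R_+u=((u|e_j))_{j\leq k},\qquad R_-c=\sum_{j\leq k}c_jf_j,\qquad
 \mathsf t=\operatorname{diag}(t_1,\dots,t_k),
\]
and put $A_1=A+R_-(1-\mathsf t)R_+$. The singular values of $A_1$ are $1$,
repeated $k$ times, and the $t_j$ with $j>k$. In particular,
$\|A_1^{-1}\|\leq h^{-1/2}$.

\smallskip
\noindent\textbf{Step I } Let $B=A_1(\widetilde P-z)^{-1}$. We show that
\begin{equation}\label{I0}
 (2\pi h)^n\ln|\det B|\to I_0(z).
\end{equation}
Up to a uniformly bounded term of rank $k=o(h^{-n})$, the operator $B-1$ is
pseudodifferential with a rapidly decreasing symbol. Its principal symbol is
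$p_z-1$, where $p_z=(p-z)/(\widetilde p-z)$. Hence $B^*B-1$ has operator norm
$\mO(1)$ and trace norm $\mO(h^{-n})$, and for each $l\geq1$,
\[
 (2\pi h)^n\tr(B^*B-1)^l\to\iint(|p_z|^2-1)^l\,dx\,d\xi .
\]
For $0<r<1$, we approximate the continuous function
$s\mapsto(s-1)^{-1}\ln\max(s,r^2)$ uniformly by polynomials. This gives
\[
 (2\pi h)^n\tr\ln\max(|B|,r)\to\iint\ln\max(|p_z|,r)\,dx\,d\xi .
\]
Let $s$ be small. If $\|Bu\|\leq s\|u\|$, then $u_1=(\widetilde P-z)^{-1}u$
satisfies $\|A_1u_1\|\leq s(\|A_1u_1\|+C\|u_1\|)$, so
$\|A_1u_1\|\leq2Cs\|u_1\|$. By Proposition \ref{prop:count}\,(1), the number of
singular values of $B$ in $[0,s]$ is therefore $\mO(h^{-n}s^2)$. This holds for
all small $s>0$, since the number is zero when $2Cs<\sqrt h$. Integrating against
$ds/s$, we get
\[
 0\leq\tr\ln\max(|B|,r)-\ln|\det B|\leq Ch^{-n}r^2 .
\]
Letting $r\to0$ proves \eqref{I0}.

\smallskip
\noindent\textbf{Step II } We work on $\mathcal G$. Since
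$P_h^\delta-z=A_1+\delta Q_\omega-R_-(1-\mathsf t)R_+$, we have
\[
 D^\delta(z)=\det E^\delta\cdot\det(1+\delta Q_\omega A_1^{-1})\cdot\det B,
\]
with the effective Hamiltonian
$E^\delta:=1-(1-\mathsf t)R_+(A_1+\delta Q_\omega)^{-1}R_-$. The middle factor
tends to $1$, since $\delta$ is exponentially small. From $A_1^{-1}R_-=R_+^*$ and
$R_+A_1^{-1}=R_-^*$, the Neumann series gives
\[
 E^\delta=E+\mO(\delta^{3/2}),\qquad
 E:=\mathsf t+\delta(1-\mathsf t)R_-^*Q_\omega R_+^* .
\]
Let $\mathsf d=\operatorname{diag}(\max(t_j,\delta))_{j\leq k}$. Then
$\|E-\mathsf d\|\leq\delta(1+2N)$, and therefore
\begin{equation}\label{Ed}
 \|\mathsf d^{-1}E^\delta\|\leq3+2N,\qquad
 \|E^{-1}\mathsf d\|\leq1+\delta(1+2N)\|E^{-1}\| .
\end{equation}
On the other hand,
\[
 h\ln\det\mathsf d=-\int_0^{h\ln(1/\delta)}\#\{j\leq k:\ t_j\leq\e^{-s/h}\}\,ds .
\]
By Theorem \ref{thm:sing}, the bound on $k$ and dominated convergence,
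\begin{equation}\label{detd}
 (2\pi h)^n\ln\det\mathsf d\to-2\pi\int_0^\tau V(z,s)\,ds .
\end{equation}
Since $k\ln(3+2N)=o(h^{-n})$, the upper bound on $u_h(z)$ follows from
\eqref{I0}, \eqref{Ed} and \eqref{detd}.

\smallskip
\noindent\textbf{Step III } Let $\Pi$ be the orthogonal projection onto the span
of $e^1,\dots,e^N$. Choose $R$, depending only on $p$ and $\Omega$, such that
$|p-z|\geq m/C$ for $|w|>R$. By \eqref{conc}, every unit vector
$u\in\cE^\pm_{\sqrt h}$ has $\|1_{\{|w|>R\}}u\|_0^2=\mO(h)$. The monomials are
orthogonal on $\{|w|>R\}$. If $C_1\gg R^2$, those outside the range of $\Pi$ have
at least half of their mass there. Hence $\|(1-\Pi)u\|_0^2=\mO(h)$.

It follows that $R_-^*Q_\omega R_+^*$ has the same law as $S_-\mathsf GS_+$, where
$\mathsf G$ is a $k\times k$ matrix with independent $\mathcal N_\C(0,1)$ entries,
and where $S_-=(R_-^*\Pi R_-)^{1/2}$ and $S_+=(R_+\Pi R_+^*)^{1/2}$ are at least
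$1/2$. Thus $E$ has the law of $\delta(1-\mathsf t)S_-(X+\mathsf G)S_+$, for a
deterministic matrix $X$.

The distance from a given column of $X+\mathsf G$ to the span of the other columns
is at most $x$ with probability at most $x^2$. The sum of the inverse squares of
these $k$ distances is $\|(X+\mathsf G)^{-1}\|_{HS}^2$. So
$\|(X+\mathsf G)^{-1}\|>s$ with probability at most $k^2/s^2$. Take
$s=\e^{\nu'/h}$ with $0<\nu'<\tau/8$. Then, with probability at least
$1-\e^{-\nu'/h}$, the event $\mathcal G$ holds and
$\delta\|E^{-1}\|\leq8\e^{\nu'/h}$.

On this event $\|E^{-1}\mathsf d\|\leq\e^{2\nu'/h}$, by \eqref{Ed}. Since
$\mathsf d^{-1}(E^\delta-E)=\mO(\delta^{1/2})$, we deduce that
$\|(E^\delta)^{-1}\mathsf d\|\leq\e^{3\nu'/h}$. Hence
\[
 \ln|\det E^\delta|\geq\ln\det\mathsf d-3\nu'k/h
 \geq\ln\det\mathsf d-C\nu'h^{-n}.
\]
Choosing $\nu'$ small enough gives the lower bound on $u_h(z)$.
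\end{proof}

\section{The limiting distribution of the eigenvalues}\label{sec:eig}
\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Identification of the limit } Let $\psi\in\mathcal C_0^\infty(\Omega)$. We
apply Lemma \ref{lem:var} to the mollified family $s\mapsto\phi_s^\nu$, integrate
over $\tau_1\leq s\leq\tau$, and let $\nu\to0$. The Hessians are bounded and
converge almost everywhere, so the integrated identity holds for $\phi_s$ itself.
We then let $\tau_1\to0$, so that $\phi_{\tau_1}\to0$ in $\mathcal C^{1,1}$. This
gives
\[
 \int\psi\,d\mu_\tau-\iint\psi(p)\,dx\,d\xi
 =-\int_0^\tau\!\!\int(\partial_s\phi_s)\,b_{\phi_s}\,
 (\Delta\psi)(p_{\phi_s})\,d\vol_{\phi_s}\,ds .
\]
The inner integrand is supported in $U$. By \eqref{obstacle}, it vanishes on
$\{S<s\}$ and on $\{S>s,\ b<0\}$, and it equals $b\,(\Delta\psi)(p)$ on
$\{S>s,\ b>0\}$. By \eqref{liou}, the inner integral is
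$\int V(z,s)\Delta\psi(z)L(dz)$. This proves \eqref{muV}. Since
$\Delta I_0=2\pi\,p_*(dx\,d\xi)$ in $\Omega$, we have
\begin{equation}\label{lap}
 \Delta I_\tau=2\pi\mu_\tau,\qquad\Delta u_h=2\pi\,(2\pi h)^n\,\Xi
 \quad\text{in }\Omega .
\end{equation}

\noindent\textbf{Convergence } The function $I_\tau$ is continuous on
$\Omega_{\rm reg}$. Indeed, $p_*(dx\,d\xi)$ has a smooth density there, and
$\int_0^\tau V(z,s)ds=\int\min(S,\tau)\,b^+d\cL_z$. Let $(z_i)$ be a dense
sequence in $\Omega_{\rm reg}$, and put
\[
 \mathcal G_l:=\mathcal G\cap\{u_h(z_i)\geq I_\tau(z_i)-1/l
 \text{ for all }i\leq l\}.
\]
By Proposition \ref{prop:det}, for each fixed $l$ this event has probability at
least $1-\e^{-c_l/h}$ for small $h$. It is therefore enough to find $l$ such that
the inequality in \eqref{mainlaw} holds on $\mathcal G_l$ for all $h\leq1/l$.

Suppose that there is no such $l$. For every $l$ we then find $h_l\leq1/l$ and a
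realization in $\mathcal G_l$ which violates the inequality. The corresponding
functions $u^{(l)}$ are subharmonic and uniformly bounded above. They do not tend
to $-\infty$ on any component of $\Omega$, since each component contains some
$z_i$. By \cite[Theorem 4.1.9]{Ho1}, a subsequence converges in
$L^1_{\rm loc}(\Omega)$ to a subharmonic function $u$, and along it
$\limsup u^{(l)}\leq u$ everywhere, with equality almost everywhere.

The upper bound of Proposition \ref{prop:det} gives $u\leq I_\tau$ almost
everywhere. The definition of $\mathcal G_l$ gives $u(z_i)\geq I_\tau(z_i)$ for all
$i$, and hence $u\geq I_\tau$ on $\Omega_{\rm reg}$ by upper semicontinuity. So
$u=I_\tau$ almost everywhere. By \eqref{lap}, the positive measures
$(2\pi h_l)^n\Xi$ converge to $\mu_\tau$ as distributions along the subsequence,
and therefore also on compactly supported continuous functions. This is a
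contradiction.

\smallskip
\noindent\textbf{The empty region } The map $p_{\phi_\tau}$ is continuous and
proper, and $\vol_{\phi_\tau}$ has full support. Hence
$\supp\mu_\tau=\Omega\cap p(\Lambda_\tau)$. Let
$\mathcal K\subset\Omega\setminus p(\Lambda_\tau)$ be compact, and put
$\phi=(1-\nu)\phi_\tau^\nu$ with $\nu>0$ small. Then $|p_\phi-z|\geq m/C$ for
$z\in\mathcal K$. By \eqref{conc} and \eqref{minmax},
\[
 \|(P_h-z)^{-1}\|\leq C\,\e^{(1-\nu)\tau/h},\qquad z\in\mathcal K .
\]
On $\mathcal G$ we thus have $\|\delta Q_\omega(P_h-z)^{-1}\|<1$ for small $h$, and
$P_h^\delta-z$ is invertible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shape}]
The difference in (1) is the image under $p_{\phi_\tau}$ of the restriction of
$\vol_{\phi_\tau}$ to $\{S<\tau\}$. By Lemma \ref{lem:cross} it is carried by
$p(\Gamma_+)$. For $n=1$, the set $\Gamma_+$ is a curve near which $p$ is a local
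diffeomorphism.

For (2), let $z\in\Omega_{\rm reg}$. At the points of $p^{-1}(z)$ where $b=0$, the
field $H_p$ annihilates $p$ and $\overline p$, so it is tangent to $p^{-1}(z)$.
Since $H_pb\neq0$, we may use $b$ as a coordinate on $p^{-1}(z)$ near these
points. Let $\lambda=(\frac32|\{p,b\}|^2)^{1/3}$. By \eqref{Sexp}, the set
$Z_+(z)\cap\{S<\tau\}$ lies between the two sets
$\{0<b<\tau^{1/3}\lambda\pm C\tau^{2/3}\}$. Integrating $b\,d\cL_z$ over it gives
\[
 V_0(z)-V(z,\tau)=\tfrac12\tau^{2/3}\int\lambda^2\,\delta_0(b)\,d\cL_z+\mO(\tau).
\]
The expansion of $\mu_\tau$ now follows from \eqref{muV}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be}
R.~Berman, \emph{Bergman kernels and local holomorphic Morse inequalities},
Math. Z. \textbf{248} (2004), 325--344.

\bibitem{BM1}
W.~Bordeaux Montrieux, \emph{Loi de Weyl presque s\^ure et r\'esolvante pour des
op\'erateurs diff\'erentiels non-autoadjoints}, Th\`ese, \'Ecole Polytechnique,
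2008.

\bibitem{BM2}
W.~Bordeaux Montrieux, \emph{Estimation de r\'esolvante et construction de
quasimode pr\`es du bord du pseudospectre}, arXiv:1301.3102.

\bibitem{CZ}
T.J.~Christiansen and M.~Zworski, \emph{Probabilistic Weyl laws for quantized
tori}, Comm. Math. Phys. \textbf{299} (2010), 305--334.

\bibitem{DSZ}
N.~Dencker, J.~Sj\"ostrand, and M.~Zworski, \emph{Pseudospectra of semiclassical
(pseudo-)differential operators}, Comm. Pure Appl. Math. \textbf{57} (2004),
384--415.

\bibitem{DiSj}
M.~Dimassi and J.~Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical
Limit}, Cambridge University Press, 1999.

\bibitem{GK}
I.C.~Gohberg and M.G.~Krein, \emph{Introduction to the Theory of Linear
Nonselfadjoint Operators}, American Mathematical Society, 1969.

\bibitem{Ha1}
M.~Hager, \emph{Instabilit\'e spectrale semiclassique pour des op\'erateurs
non-autoadjoints I: un mod\`ele}, Ann. Fac. Sci. Toulouse \textbf{15} (2006),
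243--280.

\bibitem{Ha2}
M.~Hager, \emph{Instabilit\'e spectrale semiclassique d'op\'erateurs
non-autoadjoints II}, Ann. Henri Poincar\'e \textbf{7} (2006), 1035--1064.

\bibitem{HaSj}
M.~Hager and J.~Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly perturbed
non-selfadjoint operators}, Math. Ann. \textbf{342} (2008), 177--243.

\bibitem{HP}
F.~Hansen and G.K.~Pedersen, \emph{Jensen's operator inequality}, Bull. London
Math. Soc. \textbf{35} (2003), 553--564.

\bibitem{HiSj}
M.~Hitrik and J.~Sj\"ostrand, \emph{Two minicourses on analytic microlocal
analysis}, Algebraic and Analytic Microlocal Analysis, Springer Proc. Math. Stat.,
vol.~269, Springer, 2018, pp.~483--540.

\bibitem{HSV}
M.~Hitrik, J.~Sj\"ostrand, and M.~Vogel, \emph{Weyl laws for exponentially small
singular values of the $\overline\partial$ operator}, arXiv:2505.07292.

\bibitem{Ho1}
L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I},
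Springer, 1983.

\bibitem{Ho2}
L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables},
3rd ed., North-Holland, 1990.

\bibitem{Ka}
T.~Kato, \emph{Locally coercive nonlinear equations, with applications to some
periodic solutions}, Duke Math. J. \textbf{51} (1984), 923--936.

\bibitem{MeSj}
A.~Melin and J.~Sj\"ostrand, \emph{Determinants of pseudodifferential operators
and complex deformations of phase space}, Methods Appl. Anal. \textbf{9} (2002),
177--238; arXiv:math/0111292.

\bibitem{Sj}
J.~Sj\"ostrand, \emph{Eigenvalue distribution for non-self-adjoint operators with
small multiplicative random perturbations}, Ann. Fac. Sci. Toulouse \textbf{18}
(2009), 739--795.

\bibitem{SjVo}
J.~Sj\"ostrand and M.~Vogel, \emph{Tunneling for the
$\overline\partial$-operator}, arXiv:2303.06096.

\bibitem{TE}
L.N.~Trefethen and M.~Embree, \emph{Spectra and Pseudospectra}, Princeton
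University Press, 2005.

\bibitem{Vo}
M.~Vogel, \emph{The precise shape of the eigenvalue intensity for a class of
non-selfadjoint operators under random perturbations}, arXiv:1401.8134.

\bibitem{Zw}
M.~Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}
\end{document}
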